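# Schinzel's conjecture on fields generated by values of algebraic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $t$ be a function of degree at least 2 on a curve over a number field, and choose points $P_n$ with $t(P_n)=n$. We prove Schinzel's conjecture that the field generated by $P_1,\dots,P_N$ has degree exponential in $N$, unless the cover is geometrically abelian with rational critical values. We deduce the Weak Diversity Conjecture of Bilu and Luca. For $y^2=f(x)$ with $f$ separable of even degree at least 4, we show that almost all the individual fields are distinct. All results are unconditional.

## 1. Introduction

Let $X$ be a smooth, projective, geometrically irreducible curve of genus $\mathbf g$ over a number field $k$. Let $t\in k(X)$ have degree $\nu\ge2$. For each positive integer $n$, choose $P_n\in X(\overline{\mathbb Q})$ with $t(P_n)=n$. Consider the hypothesis

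> **(S)** Some finite critical value of $t$ is not in $\mathbb Q$, or the extension $\overline{\mathbb Q}(X)/\overline{\mathbb Q}(t)$ is not abelian.

For $k=\mathbb Q$, Schinzel conjectured that (S) implies
$$[k(P_1,\dots,P_N):k]\ge e^{cN}$$
for some $c>0$ and all large $N$ (see [DZ1], [DZ2], and [BL1, Conjecture 1.5]). If (S) fails, Kummer theory bounds the degree by $e^{O(N/\log N)}$.

The Weak Diversity Conjecture of Bilu and Luca [BL1] asserts, without assuming (S), that there are $\gg N$ distinct fields among $k(P_1),\dots,k(P_N)$.

### Previous results

The following are the best results known to me. They are surveyed in [BL1] and [HO].

- Dvornicich and Zannier [DZ1] proved the general degree bound $e^{cN/\log N}$.
- They proved Schinzel's conjecture when some critical value has degree 2 or 3 over $\mathbb Q$ [DZ1]. They also proved it for rational critical values and certain monodromy groups, such as symmetric and alternating groups [DZ2].
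- Bilu and Luca [BL1] obtained $N/(\log N)^{1-\eta}$ distinct fields in general, for a small $\eta>0$.
- Weak Diversity was known for abelian covers with rational critical values [BL2], and, by work of Corvaja and Zannier [CZ], when $t$ has at least three poles.
- Assuming the $abc$ conjecture, Hasson and Obus [HO] proved Weak Diversity, and Schinzel's conjecture in the case of an irrational critical value.

### New results

Let $\Phi\in\mathbb Z[x]$ be a primitive separable polynomial whose roots are the finite critical values of $t$ and their conjugates over $\mathbb Q$. Put $R=\deg\Phi$. By Riemann–Hurwitz, $1\le R\le[k:\mathbb Q](2\mathbf g-2+2\nu)$.

**Theorem 1 (Schinzel's conjecture).** If (S) holds, then for all sufficiently large $N$,
$$[k(P_1,\dots,P_N):k]\ge 2^{N/(4R)^5}.$$

**Theorem 2 (Weak Diversity).** For every $X$ and $t$ as above, there are $\gg_{X,t}N$ distinct fields among $k(P_1),\dots,k(P_N)$.

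The following estimate takes the place of $abc$.

**Theorem 3.** Let $F\in\mathbb Z[x]$ be irreducible of degree $d\ge3$, let $e\ge2$, and put $\delta=(4d)^{-4}$. For $N,Z\ge1$, the number of integers $n\in(N/2,N]$ such that
$$F(n)=Du^e\quad\text{for some }D,u\in\mathbb Z\text{ with }|D|\le Z$$
is $O_{F,e}(N^{1/2}+ZN^{-\delta})$.

Treating each $D$ separately by [ES] gives $O(Z^{1+\varepsilon})$, which is trivial for $Z\ge N$. Theorem 3 passes this threshold in every degree, even for $e=2$.

Hasson and Obus single out $y^2=f(x)$ as apparently the hardest case of Weak Diversity. For separable $f$ of degree at least 2, Cutter, Granville and Tucker [CGT] conjectured that there are asymptotically $N$ distinct fields. We prove this in even degree.

**Theorem 4.** Let $f\in\mathbb Z[x]$ be separable of even degree at least 4. There is $\kappa>0$ such that $f(x)f(y)$ is a nonzero square for only $O_f(N^{1-\kappa})$ pairs $1\le y<x\le N$. Hence there are $N-O_f(N^{1-\kappa})$ distinct fields $\mathbb Q(\sqrt{f(n)})$ with $1\le n\le N$.

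De la Bretèche, Wang and Xu [BWX] obtained such a bound when every irreducible factor of $f$ has degree at most 3. Their result includes $\deg f=2$.

### Method

Our method resembles the "unlikely divisor" argument of Wang and Xu [WX]. They observe that a multiplicative relation among polynomial values forces divisibility by a modulus larger than the range of the variables. They factor that modulus and count roots of the resulting congruences. The configurations where this gives no saving are handled by the Bombieri–Pila bound [BP].

We study relations among fields, using ramification, as in [DZ1], to pass from fields to divisibility. We attach to $n$ a modulus $z>N$ and a Galois element that acts nontrivially on the fibre over $n$. That element can act nontrivially on the fibre over $m$ only if $z\mid\Phi(m)$.

- For rational critical values, $z=pq$ is factored between two linear factors of $\Phi$, and a commutator enforces both congruences at once. (Composite moduli were used in [BL1] to count distinct fields.)
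- For an irrational critical value, $z$ is prime. The degenerate case, in which no large prime ramifies, is controlled by Theorem 3, which we prove by a determinant method.

Throughout, $N$ is large and implied constants may depend on the fixed cover or polynomial.

## 2. Witness moduli

Choose a number field $K\supseteq k$, containing the roots of $\Phi$, such that the Galois closure $E$ of $K(X)/K(t)$ is regular over $K$. Put
$$G=\operatorname{Gal}(E/K(t)),\qquad \Gamma=\operatorname{Gal}(\overline{\mathbb Q}/K).$$
Then $G$ is the geometric monodromy group. The second alternative in (S) says that $G$ is nonabelian.

Let $\theta_1,\dots,\theta_r$ be the finite critical values, and let $F_i\in\mathbb Z[x]$ be the primitive minimal polynomial of $\theta_i$. Suitable loops around the $\theta_i$ generate the fundamental group of $\mathbb C\setminus\{\theta_1,\dots,\theta_r\}$. So we can choose inertia generators $\sigma_i\ne1$ above $\theta_i$ with
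$$G=\langle\sigma_1,\dots,\sigma_r\rangle.\tag{1}$$

If $\Phi(n)\ne0$, a choice of point above $n$ on the Galois closure gives a specialization homomorphism $\rho_n:\Gamma\to G$. The fixed field $E_n$ of its kernel is generated over $K$ by the points of $t^{-1}(n)$.

Call $n$ *good* if $\Phi(n)\neq0$ and $\rho_n$ is surjective. In that case $E_n$ is the Galois closure of $K(P_n)/K$. By Hilbert's irreducibility theorem [Se, §§3.2–3.4], all but $o(N)$ positive integers $n\le N$ are good.

We use the Specialization Inertia Theorem ([Be, Proposition 4.2], [Le, §2.2.3]). It provides $p_0$ with the following property. Let $\mathfrak P$ be a prime of $\overline{\mathbb Q}$ above $p>p_0$, with inertia group $I_{\mathfrak P}\subset\Gamma$ and valuation $v$ normalized by $v(p)=1$. If $v(n-\theta_i)>0$ for some $i$, then $\rho_n(I_{\mathfrak P})$ is conjugate to $\langle\sigma_i^{v(n-\theta_i)}\rangle$. Otherwise it is trivial.

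Enlarge $p_0$ beyond the primes dividing the discriminant or leading coefficient of $\Phi$. For $p>p_0$ and good $n$ we obtain:

**(a)** If $p\nmid\Phi(n)$, then $\rho_n$ kills every inertia group above $p$.

**(b)** If $p\mid F_i(n)$, then some inertia group $I$ above $p$ satisfies $\rho_n(I)=\langle\sigma_i^{v_p(F_i(n))}\rangle$.

To see (b), note that the roots of $F_i$ are distinct modulo $\mathfrak P$. So exactly one root $\theta$ has $v(n-\theta)>0$, and this valuation equals $v_p(F_i(n))$. Replacing $\mathfrak P$ by a conjugate, we may assume $\theta=\theta_i$. Since $\rho_n$ is surjective, a further conjugation in $\Gamma$ gives the stated equality.

**Definition.** A squarefree positive integer $z$ is a *witness* for a good integer $n$ if there is $\gamma\in\Gamma$ such that $\rho_n(\gamma)\ne1$ and, for every good $m$,
$$\rho_m(\gamma)\ne1\ \Longrightarrow\ z\mid\Phi(m).$$

**Lemma 5.** Let $\mathcal A\subset[1,N]$ be a set of good integers, each having a witness $z>N$ with at most $w$ prime factors. Then
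$$[k(P_1,\dots,P_N):k]\ge2^{|\mathcal A|/R^w},$$
and at least $|\mathcal A|/R^w$ of the fields $k(P_n)$, $n\le N$, are distinct.

*Proof.* The primitive polynomial $\Phi$ has at most $R$ roots modulo any prime. For each of the given witnesses $z>N$, the Chinese remainder theorem therefore gives
$$\#\{1\le m\le N:z\mid\Phi(m)\}\le R^w.\tag{2}$$
(Compare [WX, Proposition 2.2].)

Pick $n_1\in\mathcal A$, with witness $z_1$ and corresponding element $\gamma_1$. Delete from $\mathcal A$ every $m$ with $z_1\mid\Phi(m)$. This deletes $n_1$. Repeat until nothing remains. By (2), we obtain $n_1,\dots,n_s$ with $s\ge|\mathcal A|/R^w$.

The element $\gamma_j$ acts nontrivially on $E_{n_j}$ and trivially on $E_{n_i}$ for all $i>j$. Hence $E_{n_j}$ is not contained in the compositum $E_{n_{j+1}}\cdots E_{n_s}$. This compositum is Galois over $K$, so it does not contain $K(P_{n_j})$ either.

Thus adjoining $P_{n_s},P_{n_{s-1}},\dots,P_{n_1}$ to $K$ at least doubles the degree at each step. Both assertions follow over $K$, and hence over $k$. ∎

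## 3. Proof of Theorem 1 for rational critical values

Suppose all the $\theta_i$ are rational and $G$ is nonabelian. By (1), we may assume that $\sigma_1$ and $\sigma_2$ do not commute.

The $F_i$ are linear. Choose a constant $C\ge1$ with $|F_i(n)|\le CN$ for all $i$ and $1\le n\le N$. Let $\mathcal P$ be the set of primes in $(\sqrt{CN},N]$.

A nonzero value $F_i(n)$ has at most one prime factor in $\mathcal P$, counted with multiplicity. By Mertens' theorem, the number of $n\le N$ for which it has one is
$$\sum_{p\in\mathcal P}\Bigl(\frac Np+O(1)\Bigr)=(\log2+o(1))N.$$
Since $2\log2-1>1/3$, at least $N/3$ good integers $n\le N$ admit $p,q\in\mathcal P$ with
$$v_p(F_1(n))=v_q(F_2(n))=1.$$
Here $p\ne q$, because $\Phi$ has no repeated root modulo $p$.

By (b), there are inertia elements $\tau$ above $p$ and $\tau'$ above $q$ with $\rho_n(\tau)=\sigma_1$ and $\rho_n(\tau')=\sigma_2$. Put $\gamma=[\tau,\tau']$. Then $\rho_n(\gamma)\ne1$.

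If $m$ is good and $\rho_m(\gamma)\ne1$, then both $\rho_m(\tau)$ and $\rho_m(\tau')$ are nontrivial. By (a), $pq\mid\Phi(m)$. So $pq>N$ is a witness for $n$.

Lemma 5 now gives degree at least $2^{N/(3R^2)}$, and at least $N/(3R^2)$ distinct fields. ∎

## 4. Proof of Theorem 3

We factor $n-\alpha$, for a root $\alpha$ of $F$, and apply a determinant method to the factors. This starting point comes from work of Heath-Brown [HB2] and Reuss [Re] on power-free values. We confine the power-free factor to a very small cube and show that it lies on a hypersurface there.

Let $L=\mathbb Q(\alpha)$. Subscripts $1,\dots,d$ on elements of $L$ denote their complex conjugates under the $d$ embeddings of $L$. Call the integers counted in Theorem 3 *solutions*.

### Step 1: Factorization

Let $a$ be the leading coefficient of $F$. For a solution $n$, write
$$(a(n-\alpha))=\mathfrak d\mathfrak u^e,$$
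where $\mathfrak d,\mathfrak u$ are integral ideals and $\mathfrak d$ is free of $e$th powers.

Suppose $p\mid F(n)$ and $p\nmid a\operatorname{disc}F$. Exactly one prime ideal above $p$ divides $a(n-\alpha)$. It has norm $p$ and occurs with exponent $v_p(F(n))$. So the exponent of $p$ in $\operatorname{Nm}\mathfrak d$ is the least nonnegative residue of $v_p(F(n))$ modulo $e$, which is at most $v_p(D)$. The excluded primes contribute a bounded factor. Hence $\operatorname{Nm}\mathfrak d\ll Z$.

Fix integral representatives $\mathfrak c$ of the ideal classes, and a positive integer $h$ divisible by every $\mathfrak c^e$. Choose $\mathfrak c$ so that $\mathfrak c\mathfrak u=(\xi)$ is principal. Then
$$ha(n-\alpha)=\beta\xi^e,\qquad\beta,\xi\in\mathcal O_L\setminus\{0\},\qquad|\operatorname{Nm}\beta|\ll Z.\tag{3}$$

By Dirichlet's unit theorem, we can multiply $\xi$ by a unit so that all conjugates of $\beta$ have comparable size. Let $B\ge1$ be the power of 2 with $B\le|\operatorname{Nm}\beta|^{1/d}<2B$. Taking norms in (3) gives $B\ll N$. Since $e\ge2$,
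$$B^d\ll Z,\qquad|\beta_i|\asymp B,\qquad|\xi_i|\ll Y:=(N/B)^{1/2}.\tag{4}$$

Fix one such pair $(\beta,\xi)$ for each solution. For $i\ne j$, equation (3) gives
$$\Bigl(\frac{\xi_i}{\xi_j}\Bigr)^e=\frac{\beta_j}{\beta_i}\,g_{ij}(n)^e,\qquad g_{ij}(x)=\Bigl(\frac{x-\alpha_i}{x-\alpha_j}\Bigr)^{1/e},\tag{5}$$
where we take the principal branch. On $[N/2,N]$ we have $g_{ij}=1+O(N^{-1})$ and $g_{ij}'\ll N^{-2}$.

### Step 2: Each $\beta$ comes from $O(1)$ solutions

Fix $\beta$. By (5), $\xi_i/\xi_j=\zeta_{ij}g_{ij}(n)$, where $\zeta_{ij}^e=\beta_j/\beta_i$. There are $O(1)$ possible systems $(\zeta_{ij})$.

Suppose that solutions $n\ne n'$ have the same $\beta$ and the same system, with second factors $\xi,\xi'$. The algebraic integer $\xi_1\xi_2'-\xi_2\xi_1'$ is nonzero, because $g_{12}^e$ is injective. Each of its conjugates has the form
$$\xi_i\xi_j'-\xi_j\xi_i'=\xi_j\xi_j'\zeta_{ij}\bigl(g_{ij}(n)-g_{ij}(n')\bigr)\ll\frac{|n-n'|}{N}.$$
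Some conjugate has modulus at least 1, so $|n-n'|\gg N$. This proves the claim.

There are $O(B^d)$ elements $\beta\in\mathcal O_L$ satisfying (4). Hence the solutions with $B\le N^{1/(2d)}$ number $O(N^{1/2})$. From now on, fix $B>N^{1/(2d)}$.

### Step 3: A determinant in each small cube

Put $H=N^\delta$, so that $H/B\le N^{-1/(4d)}$. Fix an integral basis of $\mathcal O_L$. The coordinates of $\beta$ are $O(B)$, and we cover their range by $O((B/H)^d)$ cubes of side $H$. We will show that each cube accounts for $O(H^{d-1})$ solutions.

Fix a cube and one value $\beta^*$ in it that comes from a solution. For any $\beta$ in the cube, let $\mathbf z\in\mathbb Z^d\cap[-H,H]^d$ be the coordinate vector of $\beta-\beta^*$. Then
$$\beta_i=\lambda_i(\mathbf z),$$
where $\lambda_1,\dots,\lambda_d$ are affine-linear polynomials with linearly independent linear parts. Moreover,
$$\lambda_i(\mathbf z)/\beta_i^*=1+O(N^{-1/(4d)}).$$

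Expand $(\lambda_j/\beta_j^*)^{1/e}(\lambda_i/\beta_i^*)^{-1/e}$ by the binomial series. Let $Q_{ij}\in\mathbb C[\mathbf z]$ be the part of total degree at most $4d$. The truncation error is $O(N^{-1})$. Thus (5) gives
$$\xi_i/\xi_j=\omega_{ij}Q_{ij}(\mathbf z)+O(N^{-1}),\qquad\omega_{ij}^e=\beta_j^*/\beta_i^*.\tag{6}$$
Split the solutions in the cube into $O(1)$ classes according to the system $(\omega_{ij})$, and fix one class $\mathcal C$.

Put $T=16d^3$. Let $M$ and $M'$ be the numbers of monomials $\mathbf z^\mu$ of degree at most $T$ and at most $T-4d$, respectively. Then
$$\frac{M'}M=\prod_{l=1}^d\Bigl(1-\frac{4d}{T+l}\Bigr)\ge1-\frac1{4d},\qquad H^{2T}=N^{1/(8d)}.\tag{7}$$

Take any $2M$ solutions in $\mathcal C$. For $i\ne j$, let $\Delta_{ij}$ be the $2M\times2M$ determinant with one row
$$\bigl((\xi_j\mathbf z^\mu)_{|\mu|\le T},\ (\xi_i\mathbf z^\mu)_{|\mu|\le T}\bigr)$$
for each of these solutions. All entries are $O(YH^T)$.

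For $|\mu|\le T-4d$, the column with entries $\omega_{ij}\xi_jQ_{ij}(\mathbf z)\mathbf z^\mu$ is a complex linear combination of the first $M$ columns. Subtract it from the column $\xi_i\mathbf z^\mu$. By (6), this produces $M'$ columns whose entries are $O(YH^T/N)$. Using $Y^2\le N^{1-1/(2d)}$ and (7), we get
$$\Delta_{ij}\ll(YH^T)^{2M}N^{-M'}\le N^{M\left(-\frac1{2d}+\frac1{8d}+\frac1{4d}\right)}=N^{-M/(8d)}.$$
The implied constant depends only on $F$ and $e$.

Each $\Delta_{ij}$ is an algebraic integer, and all its conjugates are among the $\Delta_{i'j'}$. For large $N$ these all have modulus less than 1. So every $\Delta_{ij}$ vanishes.

The corresponding matrix with one row for every member of $\mathcal C$ therefore has rank less than $2M$. This is also true if $|\mathcal C|<2M$. So for each of $i=2,3$ there are $U_i,V_i\in\mathbb C[\mathbf z]$, of degree at most $T$ and not both zero, such that
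$$U_i(\mathbf z)\xi_i=V_i(\mathbf z)\xi_1\qquad\text{throughout }\mathcal C.\tag{8}$$

### Step 4: A nonzero polynomial vanishing on the class

We construct a nonzero $W\in\mathbb C[\mathbf z]$ of bounded degree that vanishes on $\mathcal C$. If some $U_i$ is the zero polynomial, take $W=V_i$.

Otherwise, note that (3) implies
$$(\alpha_2-\alpha_3)\beta_1\xi_1^e+(\alpha_3-\alpha_1)\beta_2\xi_2^e+(\alpha_1-\alpha_2)\beta_3\xi_3^e=0.$$
Multiply by $(U_2U_3/\xi_1)^e$ and use (8). This shows that
$$W=(\alpha_2-\alpha_3)\lambda_1(U_2U_3)^e+(\alpha_3-\alpha_1)\lambda_2(V_2U_3)^e+(\alpha_1-\alpha_2)\lambda_3(U_2V_3)^e$$
vanishes on $\mathcal C$.

To see that $W\ne0$, use $\lambda_1,\dots,\lambda_d$ as variables and order monomials lexicographically. If the $i$th summand is nonzero, its leading exponent vector is congruent modulo $e$ to the $i$th unit vector. So the nonzero summands have distinct leading monomials. The first summand is nonzero, and hence so is $W$.

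A nonzero polynomial of degree at most $2eT+1$ has $O(H^{d-1})$ zeros in $\mathbb Z^d\cap[-H,H]^d$, uniformly in its coefficients. By Step 2, each cube therefore accounts for $O(H^{d-1})$ solutions.

Summing over the cubes gives $O(B^d/H)$. Summing over the powers of two $B\ll Z^{1/d}$ gives $O(ZN^{-\delta})$. ∎

## 5. Proof of Theorem 1 for an irrational critical value

Suppose $\theta_1\notin\mathbb Q$. Put $F=F_1$ and $d=\deg F$, so that $2\le d\le R$. Let $e\ge2$ be the order of $\sigma_1$. Put $\delta=(4d)^{-4}$ and $\eta=3\delta/4$.

Choose a constant $C\ge1$ with $|F(n)|\le(CN)^d$ for $1\le n\le N$, and define
$$A(n)=\prod_{p\le CN}p^{v_p(F(n))}.$$

Let $\varrho(m)$ count the roots of $F$ modulo $m$. Huxley's bound [WX, Lemma 2.1] gives $\varrho(p^j)\ll1$. The prime ideal theorem gives
$$\sum_{p\le x}\frac{\varrho(p)\log p}p=\log x+O(1).$$
As in Chebyshev's classical argument, it follows that
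$$\sum_{N/2<n\le N}\log A(n)\le\sum_{p\le CN}\ \sum_{\substack{j\ge1\\p^j\le(CN)^d}}\varrho(p^j)\Bigl(\frac N{2p^j}+1\Bigr)\log p=\frac N2\log N+O(N).$$
Here the terms "$+1$" contribute $O(\pi(CN)\log N)=O(N)$, and the remaining terms with $j\ge2$ also contribute $O(N)$.

By Markov's inequality, at least
$$\Bigl(\frac{\eta}{2(1+\eta)}-o(1)\Bigr)N$$
integers $n\in(N/2,N]$ satisfy $A(n)\le N^{1+\eta}$. For all but $o(N)$ of these, $|F(n)|/A(n)$ is not an $e$th power:

- If $d\ge3$, this follows from Theorem 3 with $Z=N^{1+\eta}$, since $\eta<\delta$.
- If $d=2$, the quotient lies in $(1,(CN)^2]$ and has no prime factor up to $CN$. It is therefore prime.

Since $\eta/(2(1+\eta))>\delta/4$, at least $\delta N/4$ good integers $n\le N$ admit a prime $p>CN$ with $e\nmid v_p(F(n))$.

For such $n$, (b) supplies an inertia element $\gamma$ above $p$ with $\rho_n(\gamma)\ne1$. By (a), $p$ is a witness for $n$. Apply Lemma 5 with $w=1$. Since
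$$\frac{\delta N}{4R}\ge\frac N{(4R)^5},$$
we obtain the required degree bound, and also at least $N/(4R)^5$ distinct fields. Together with §3, this proves Theorem 1. ∎

## 6. Proof of Theorem 2

By §5, we may assume that all finite critical values are rational, so that $\Phi=\pm F_1\cdots F_r$ with each $F_i$ linear. This case is elementary (compare [BL2]).

Fix $y>p_0$, and then $J$, such that
$$r\sum_{p>y}p^{-2}<\tfrac14,\qquad r\sum_{p\le y}p^{-J}<\tfrac14.$$
Discard those good $n\le N$ for which some $F_i(n)$ is divisible by $p^2$ with $p>y$, or by $p^J$ with $p\le y$. Only primes $p\ll\sqrt N$ can occur, so we discard at most $N/2+O(\sqrt N)$ integers. At least $N/3$ good integers remain.

A prime $p>y$ divides at most one of the $F_i(n)$. So for each remaining $n$, $|\Phi(n)|$ is a bounded integer times a product of distinct primes exceeding $y$. By (a) and (b), these are exactly the primes $p>y$ above which $E_n/K$ ramifies.

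Thus $k(P_n)$ determines $E_n$, which determines $\Phi(n)$, and hence $n$, up to $O(1)$ possibilities. ∎

## 7. Proof of Theorem 4

This section is independent of the others. It combines Padé approximation, in the spirit of Runge's method, with Heath-Brown's $p$-adic determinant method [HB1]. The resulting curves are treated much as in [WX, Lemmas 2.5–2.7].

Let $f$ have degree $2h$ and leading coefficient $a$. A *pair* means a pair $(x,y)$ counted in Theorem 4.

By [ES, Theorem 1(b)] (see [BWX, §3]), the equation $f(x)=Du^2$ has $O_{f,\varepsilon}(|D|^\varepsilon)$ integer solutions for each integer $D\ne0$. Hence
$$\text{each integer belongs to }O(N^\varepsilon)\text{ pairs.}\tag{9}$$

### Small integer-valued functions

The series $g(x)=\sqrt{f(x)/a}=x^h+\cdots$ lies in $\mathbb Q((1/x))$ and converges for large $x$. It is not a rational function. Its continued fraction convergents give $p_j,q_j\in\mathbb Z[x]$ for $j\ge1$, with $d_j=\deg q_j$ strictly increasing, such that
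$$r_j(x):=q_j(x)g(x)-p_j(x)=O_j(x^{-d_j}).$$

List the monomials in two variables by increasing degree, and let $m(s)$ be the sum of the degrees of the first $s$. Since $m(s)/s\to\infty$, we may fix $s\ge2$ with $m(s)>8(h+1)s$.

By (9), there are $O(N^{1-1/d_s+\varepsilon})$ pairs with $y\le N^{1-1/d_s}$. Consider any other pair. Then $z=ag(x)g(y)$ is a nonzero integer with $z^2=f(x)f(y)$. For $j\le s$, define the integer
$$\phi_j=q_j(x)q_j(y)z-ap_j(x)p_j(y).$$
It satisfies
$$\phi_j=a\bigl(r_j(x)q_j(y)g(y)+p_j(x)r_j(y)\bigr)\ll N^h(x/y)^{d_j}\le N^{h+1}.\tag{10}$$

### Covering the pairs by curves

Fix $16h+1$ primes in $[N^{1/8},2N^{1/8}]$. Since $z\ll N^{2h}$, one of them, say $\ell$, does not divide $2z$. Sort the pairs by $\ell$ and by $(x,y,z)\bmod\ell$. This gives $O(N^{1/4})$ classes.

Fix a class and a member $(x_0,y_0)$. By the binomial series, $z$ is given on this class by a power series in $x-x_0$ and $y-y_0$ with coefficients in $\mathbb Z_\ell$. The same is then true of each $\phi_j$.

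Form the determinant of the values of $\phi_1,\dots,\phi_s$ at any $s$ members of the class, and expand it multilinearly into monomials. Terms with a repeated monomial vanish, so the determinant is divisible by $\ell^{m(s)}$. By (10), it is $O(N^{(h+1)s})$. By the choice of $s$, it is zero.

So a nontrivial relation $\sum c_j\phi_j=0$, with $c_j\in\mathbb Q$, holds throughout the class. It has the form $U(x,y)z=V(x,y)$. Here $U=\sum c_jq_j(x)q_j(y)$ is nonzero, because the $d_j$ are distinct. The class therefore lies on the curve
$$U(x,y)^2f(x)f(y)-V(x,y)^2=0.$$
This polynomial has bounded degree. It is nonzero because $f(x)f(y)$ is not a square in $\mathbb C(x,y)$.

### Counting on the components

We claim that each irreducible component contains $O(N^{1/2+\varepsilon})$ pairs. For components of degree at least 2, this is the Bombieri–Pila bound [BP, Theorem 4], which is uniform in the coefficients. For horizontal and vertical lines it follows from (9).

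On any other line containing two pairs, the pairs have the form $(x_1+bu,y_1+cu)$ with $u\in\mathbb Z$ and $|u|\le N$. Here $x_1,y_1,b,c$ are integers of size at most $N$, and $bc\ne0$. Put
$$\psi(u)=f(x_1+bu)f(y_1+cu).$$

Suppose $\psi$ is a square in $\mathbb C[u]$. Then the affine map $x\mapsto y$ defining the line permutes the roots of $f$, so it has finite order. As its slope is rational, the line is either $y=x$ or $x+y=2\mu$, where $\mu$ is the mean of the roots of $f$. These lines contain $O(1)$ pairs.

Otherwise, write $\psi=\psi_1\psi_2^2$ in $\mathbb Z[u]$, with $\psi_1$ separable and nonconstant. The discriminant of $\psi_1$ and the leading coefficient of $\psi$ have size $N^{O(1)}$, so only $O(\log N)$ primes divide them. For every other sufficiently large prime $p$, Weil's bound shows that $\psi(u)$ is a nonsquare for at least $p/3$ residues $u\bmod p$. The large sieve with primes up to $\sqrt N$ leaves $O(N^{1/2}\log N)$ values of $u$. This proves the claim.

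The total number of pairs is therefore $O(N^{1-1/d_s+\varepsilon}+N^{3/4+\varepsilon})$, which proves Theorem 4. ∎
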